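\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Hank}{\mathsf{H}}
\newcommand{\Dense}{\mathsf{Dense}}
\newcommand{\Lossy}{\mathsf{Lossy}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bX}{\bm{X}}
\newcommand{\bn}{\bm{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{No graph has a low-degree sum-of-squares proof\\ of optimal expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

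\begin{document}
\maketitle

\begin{abstract}
We ask how much small-set expansion can be certified when we are free to design the graph. In a random $d$-regular graph, small sets induce average degree about $2$ and have about $d-1$ neighbors per vertex. No explicit graphs are known to match this.

We prove that for large $d$, \emph{no} graph has a low-degree sum-of-squares proof of expansion close to these values. Fix $d$ and $\delta>0$. On every $d$-regular graph with $n$ vertices, degree $\Omega(\log n/\log\log n)$ is needed to prove that sets of size at most $\delta n$ induce average degree below $d^{1/3}/4$. On every $(d_1,d_2)$-biregular graph with $2\le d_1\le d_2$, the same degree is needed to prove that small left sets expand by more than $d_1-\sqrt{d_1}/20$. Both bounds persist when the proof may add, at no cost, true low-degree inequalities on polylogarithmically many vertices. We also show that a small second eigenvalue is itself an obstruction to certifying lossless expansion.

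The proof uses the expansion of the graph against itself. If small sets are sparse, then a branching random walk with many offspring dies out inside every small set. We glue the resulting local distributions into one pseudo-distribution over small dense sets.
\end{abstract}

\tableofcontents

\section{Introduction}

A family of $d$-regular graphs is \emph{ultra-lossless} if, for every $\eps>0$, all sets containing a small enough constant fraction of the vertices induce average degree at most $2+\eps$. Random regular graphs have this property, and their small sets have almost $d-1$ neighbors per vertex \cite{HLW06}. Eigenvalues prove much less. In a Ramanujan graph they give average degree about $\sqrt d$ and about $d/2$ neighbors per vertex \cite{Kah95}.

Hsieh, McKenzie, Mohanty and Paredes \cite{HMMP24} identified the lack of a tractable certificate as a main difficulty in constructing vertex expanders, and asked for edge expansion beyond the spectral bound. Their tripartite line product shows that a certificate can be built into a graph, by combining a spectral expander with a constant-sized gadget. This approach led to explicit lossless expanders \cite{HLMOZ25,HLMRZ25}, and \cite{HLMRZ25} posed ultra-lossless expansion as the next goal.

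One might hope to reach that goal with a better design. This paper shows that no design has a low-degree \emph{sum-of-squares} (SoS) proof that comes close. The SoS system can use eigenvalue bounds, Cauchy--Schwarz, and exhaustive checks of constant-sized gadgets. Our result is a barrier: we do not construct ultra-lossless expanders, and that problem remains open.

\subsection{Our results}

We encode a set of vertices by its indicator $y\in\{0,1\}^V$, and write $|y|=\sum_v y_v$ and $n=|V|$. For a graph $G$ on $V$, the existence of a small set of average degree at least $a$ is expressed by
\[
\Dense(G,\delta,a):\qquad 1\le |y|\le\delta n,\qquad 2\sum_{\{u,v\}\in E(G)}y_uy_v\ge a|y|.
\]
For a $(d_1,d_2)$-biregular graph with left side $V$ and right side $V'$, the existence of a small set that loses $\ell$ neighbors per vertex is expressed by
\[
\Lossy(G,\delta,\ell):\qquad 1\le|y|\le\delta n,\qquad \sum_{r\in V'}\Big(1-\prod_{v\in N(r)}(1-y_v)\Big)\le(d_1-\ell)|y|.
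\]
To certify expansion is to refute one of these systems. Throughout, $\delta\in(0,1]$.

\begin{definition}[Refutation]\label{def:ref}
Let $j,k\ge1$. A \emph{$(j,k)$-refutation} of a system $g_1,g_2,g_3\ge0$ is an identity of functions on $\{0,1\}^V$,
\[
-1=\sum_{I\subseteq\{1,2,3\}}s_I\prod_{i\in I}g_i+\sum_\iota q_\iota .
\]
Each $s_I$ is a sum of squares of polynomials of degree at most $j$. Each $q_\iota$ is nonnegative on $\{0,1\}^V$, has degree at most $2j$, and depends on at most $k$ variables.

One of the above systems is \emph{$c$-hard} if all its $(j,k)$-refutations satisfy
\[
j\log(2jk/\delta)\ge c\log n.
\]
\end{definition}

An ordinary SoS refutation of degree $2j$ is a $(j,1)$-refutation. So for constant $\delta$, a $c$-hard system needs SoS degree $\Omega(\log n/\log\log n)$. For constant $j$, it has no refutation even when $k$ and $1/\delta$ are small powers of $n$. A satisfiable system has no refutation at all, and is hard by default.

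\begin{theorem}[Edge expansion]\label{thm:edge}
For every $d\ge3$ there is $c>0$ such that $\Dense(G,\delta,\frac14 d^{1/3})$ is $c$-hard for every $d$-regular graph $G$ and every $\delta$.
\end{theorem}

\begin{theorem}[Vertex expansion]\label{thm:vertex}
For all $2\le d_1\le d_2$ there is $c>0$ such that $\Lossy(G,\delta,\frac1{20}\sqrt{d_1})$ is $c$-hard for every $(d_1,d_2)$-biregular graph $G$ and every $\delta$.
\end{theorem}

\begin{remark}
These theorems assume nothing about the girth, the spectrum or the origin of $G$. For large degrees and small $\delta$, both systems are unsatisfiable for most graphs. The thresholds $d^{1/3}/4$ and $\sqrt{d_1}/20$ do not deteriorate as the SoS degree grows.
\end{remark}

\begin{remark}
Lossless expanders with expansion $(1-\eps)d$ exist with $d=O(1/\eps)$. By Theorem~\ref{thm:vertex}, those with a low-degree SoS proof need $d=\Omega(1/\eps^2)$.
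\end{remark}

\paragraph{Spectral expansion as an obstruction.}
The smaller the second eigenvalue, the stronger our lower bounds become. Here $\lambda_2$ is the second largest eigenvalue of the unnormalized adjacency matrix.

\begin{theorem}\label{thm:spectral}
The following systems are $c$-hard, with $c>0$ depending only on the degrees.
\begin{enumerate}
\item $\Dense(G,\delta,0.2\sqrt d)$, for every $d$-regular $G$ with $d\ge100$ and $\lambda_2\le2\sqrt d$.
\item $\Lossy(G,\delta,\eps d_1)$ with $\eps=\frac{d_2}{50(\lambda_2^2+d_2)}$, for every $(d_1,d_2)$-biregular $G$ with $2\le d_1\le d_2$.
\end{enumerate}
\end{theorem}

\begin{remark}
It is asked in \cite{HMMP24} whether small sets $S$ in random Cayley graphs span at most $0.1\sqrt d\,|S|$ edges. This is the threshold in the first part. The second part shows that the conjecture of Kamber and Kaufman \cite{KK22}, that the Ramanujan graphs of \cite{LPS88} are lossless, has no low-degree SoS proof.
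\end{remark}

\subsection{Context and related work}

\paragraph{Explicit constructions.}
Unique-neighbor expanders were first constructed in \cite{AC02}, and one-sided lossless expanders in \cite{CRVW02}. Two-sided expansion was then raised from $\Omega(d)$ unique neighbors \cite{HMMP24} to about $3d/5$ neighbors \cite{HLMOZ25} and to $(1-\eps)d$ neighbors \cite{HLMRZ25}. Further lossless objects are still wanted. For example, suitable lossless cubical complexes would give good quantum locally testable codes \cite{CLRTT26}.

\paragraph{Limits of spectral methods.}
Kahale \cite{Kah95} and Kamber and Kaufman \cite{KK22} found excellent spectral expanders that contain poorly expanding sets. Such examples limit what follows from the value of $\lambda_2$. They do not limit proofs that use other features of a specially designed graph.

\paragraph{Lower bounds on random graphs.}
The closest work is by Kunisky and Yu \cite{KY24}. Assuming a conjecture on detecting random lifts, they show that Kahale's bounds are optimal among efficient certificates for random regular graphs. They support the conjecture with lower bounds for the local statistics hierarchy of \cite{BMR21}, at degree two in the solution variables. SoS lower bounds are known for densest $k$-subgraph in Erd\H{o}s--R\'enyi graphs of polynomial degree \cite{JPRX23}, and for independent set at constant average degree \cite{KPX24}. These results concern random inputs; see Table~\ref{tab:prior}.

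\begin{table}[ht]
\centering\small
\caption{Comparison with earlier unconditional lower bounds.}\label{tab:prior}
\begin{tabular}{llll}
\hline
Work & Problem & Graphs & Degree\\ \hline
\cite{JPRX23} & densest $k$-subgraph & random, polynomial degree & $n^{\Omega(1)}$\\
\cite{KPX24} & independent set & random, constant average degree & constant $D$, loses $O(D^4)$\\
\cite{KY24} & detecting lifts & random regular & $2$, with local statistics\\ \hline
this paper & small-set expansion & all regular, constant degree & $\Omega(\log n/\log\log n)$\\ \hline
\end{tabular}
\end{table}

\subsection{Technical overview}

\paragraph{Where the exponent comes from.}
Suppose small sets in $G$ have average degree below $a$, since otherwise there is nothing to refute. By a standard orientation argument \cite{Hay06}, small induced subgraphs then have spectral radius at most $2\sqrt{ad}$. Let each particle have a Poisson number of children at each neighboring vertex, with mean $\theta\approx1/\sqrt{ad}$. When confined to a small set, this process dies out. Yet a particle far from the boundary has $\theta d\approx\sqrt{d/a}$ children. So the occupied set looks locally as if it had average degree $\sqrt{d/a}$, which exceeds $a$ when $a\ll d^{1/3}$.

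This is a finite form of transient branching random walk \cite{BP94}, and is related to the $\ell^2$-bounded phase of percolation \cite{Hut20}. That a property should obstruct its own proof recalls natural proofs \cite{RR97}, although our argument is unconditional.

\paragraph{From local distributions to a global one.}
Gluing distributions on small sets is the usual route to Sherali--Adams lower bounds \cite{CMM09}. For SoS we must also make one global moment matrix positive semidefinite, with no information about the spectrum of $G$. We work first with the moments of a \emph{single cluster}, in three steps.
\begin{enumerate}
\item On a small set, we write the cluster moment matrix as an explicit sum of two positive forms.
\item We stop the process after $R=\Theta(\log n)$ generations. The resulting matrices are defined on all of $G$. On every small set they are within $n^{-\Omega(1)}$ of the true ones in operator norm.
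\item The global matrix may still have large negative eigenvalues. We remove them by adding high even powers of the offending matrices. These powers have tiny rows, because each row sees only a small set. The correction must be made a function of the union of its two indices. We show that doing so costs almost nothing in operator norm.
\end{enumerate}
Polynomials in the adjacency matrix are used to build degree-two pseudo-moments in \cite{BMR21,KY24}. The third step lets us use this device at higher degree.

Finally we take a formal Poisson union of clusters. As in Schoenberg's theorem \cite{Sch38}, this exponentiates the moment kernel entrywise and preserves positivity. A few independent points absorb the remaining error.

\subsection{Open questions}

\begin{question}
Do Theorems~\ref{thm:edge} and \ref{thm:vertex} hold up to SoS degree $n^{\Omega(1)}$?
\end{question}
Our truncation becomes visible to polynomials that can test a whole path of length $R$, so a new idea is needed beyond logarithmic degree.

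\begin{question}
Can ultra-lossless expanders be constructed by reasoning that SoS does not capture, such as linear algebra over finite fields \cite{Gri01}?
\end{question}

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:clusters}, \ref{sec:trunc} and \ref{sec:repair} carry out the three steps above. Section~\ref{sec:exp} builds the pseudo-expectation, and Section~\ref{sec:lower} deduces the main theorems. Appendix~\ref{app:conc} handles the global constraints.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Polynomials are treated as functions on $\{0,1\}^V$. We write $y_A=\prod_{v\in A}y_v$ and $z_A=\prod_{v\in A}(1-y_v)$. Norms are Euclidean or operator norms, and $W_U$ is the principal submatrix of $W$ on $U$. We set $W(v,B)=\sum_{u\in B}W(v,u)$. Random variables are in boldface.

We use three standard facts. If $|M|\le M'$ entrywise then $\|M\|\le\|M'\|$. A nonnegative matrix with row sums at most $r$ and column sums at most $r'$ has norm at most $\sqrt{rr'}$. Entrywise products of positive semidefinite matrices are positive semidefinite.

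\paragraph{Pseudo-expectations.}
A \emph{pseudo-expectation of degree $2D$} is a linear functional $\pE$ on polynomials of degree at most $2D$, with $\pE1=1$ and $\pE p^2\ge0$ whenever $\deg p\le D$. It satisfies Cauchy--Schwarz. It is nonnegative on every nonnegative function of at most $D$ variables, because such a function is a square.

Let $\mathcal I$ be the family of nonempty subsets of $V$ of size at most $D$. For a function $\nu$ on nonempty sets of size at most $2D$, its \emph{moment matrix} is
\[
\Hank(\nu)(A,B)=\nu(A\cup B),\qquad A,B\in\mathcal I.
\]

\begin{definition}[Subcritical matrix]
Let $\Delta\ge2$. A symmetric nonnegative $V\times V$ matrix $W$ with zero diagonal is \emph{$\Delta$-subcritical} if each row has at most $\Delta$ nonzero entries, and $\|W_U\|\le0.49$ whenever $|U|\le\sqrt n$.
\end{definition}

In Sections~\ref{sec:clusters}--\ref{sec:exp} we fix such a $W$ and assume that $n$ is large in terms of $\Delta$. Distances and neighborhoods $\Ball(\cdot,r)$ refer to the \emph{support graph} of $W$, so $|\Ball(v,r)|\le\Delta^{r+1}$. Put
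\[
w=\max_v\sum_uW(v,u)^2,\qquad w_\infty=\max_{u,v}W(u,v),\qquad \gamma=1-2w-\tfrac12w_\infty.
\]
Since $w\le0.49^2$ and $w_\infty\le0.49$, we have $\gamma\ge1/4$.

\section{Branching clusters in small sets}\label{sec:clusters}

Fix $U\subseteq V$ with $|U|\le\sqrt n$. In this section all sites lie in $U$, and $W$ stands for $W_U$.

Start with one particle at $v$. Independently, each particle at a site $u$ has a $\mathrm{Poisson}(W(u,u'))$ number of children at each site $u'$. Generation $i$ has $W^i(v,u)$ particles at $u$ in expectation, so the family tree is almost surely finite. Let $\bX_v$ be the set of occupied sites, and let $\bn_v\ge1$ be the total number of particles at $v$. Processes started at different sites are independent.

\begin{lemma}[Cluster measure]\label{lem:measure}
There is a finite measure $\mu_U$ on nonempty subsets of $U$ such that, for every set function $\phi$ and every $v\in U$,
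\begin{align}
\int\phi(X)\one[v\in X]\,d\mu_U&=\E[\phi(\bX_v)/\bn_v],\label{eq:palm}\\
\int\phi(X)\,d\mu_U&=\sum_v\E\phi(\bX_v)-\frac12\sum_{u,v}W(u,v)\,\E\phi(\bX_u\cup\bX_v).\label{eq:euler}
\end{align}
\end{lemma}

\begin{proof}
This is the usual rerooting invariance of Poisson trees \cite{AL07}. For a finite tree $T$ whose vertices $a$ carry sites $x_a$, put
\[
\mathrm{wt}(T)=\prod_a e^{-W(x_a,U)}\prod_{\{a,b\}\in E(T)}W(x_a,x_b).
\]
By induction on height, the process started at $x_o$ produces the rooted tree $(T,o)$ with probability $\mathrm{wt}(T)/|\Aut(T,o)|$, where automorphisms preserve sites. By the orbit--stabilizer theorem, summing a function of $(T,o)$ over $o\in T$ and over unrooted classes $T$ with mass $\mathrm{wt}(T)/|\Aut(T)|$ gives the sum of its expectations over all starting sites.

Let $\mu_U$ be the image of this mass under the map to the occupied set. Summing over the roots at site $v$ gives \eqref{eq:palm}. For \eqref{eq:euler}, use $1=\sum_{o\in T}(1-\frac12\deg o)$. By the Poisson size-biasing identity, summing over a child of the root amounts to adding one independent child at $u$ with weight $W(v,u)$.
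\end{proof}

\begin{lemma}[Clusters are locally dense]\label{lem:stats}
For $v\in U$ and $B\subseteq U\setminus\{v\}$,
\[
\tfrac12\le\mu_U(v\in X)\le1,\qquad
\mu_U(v\in X,\ X\cap B\ne\emptyset)\ge\gamma\big(1-e^{-W(v,B)}\big).
\]
\end{lemma}

\begin{proof}
For $i\ge2$ we have $W^i(u,v)=\ip{We_u,W^{i-2}We_v}\le0.49^{i-2}w$. Hence $\sum_{i\ge2}W^i(u,v)\le2w$. In particular $\E\bn_v\le1+2w\le2$, and the first claim follows from \eqref{eq:palm} and Jensen's inequality.

The root has a child in $B$ with probability $1-e^{-W(v,B)}$. Given this event, its children are stochastically dominated by an unconditioned family together with one extra child in $B$. (Give the children Poisson arrival times and condition on the first arrival in $B$.) So the conditional mean of $\bn_v-1$ is at most $2w+(w_\infty+2w)$. Now use \eqref{eq:palm} and the inequality $1/x\ge1-(x-1)/2$ for integers $x\ge1$.
\end{proof}

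\subsection{An explicit decomposition}

Let $\nu_U(A)=\mu_U(A\subseteq X)$. The matrix $\Hank(\nu_U)$ is positive semidefinite because $\mu_U$ is a measure. We need a reason for this that survives truncation.

For $t\in[0,1]$, the \emph{$t$-coupled process} has three kinds of particles: shared, first and second. The root is shared. A shared particle has shared children with means $tW$, and children of each other kind with means $(1-t)W$. Any other particle has children of its own kind with means $W$. Let $\bX_v$ be the sites occupied by shared or first particles, and $\bX'_v$ those occupied by shared or second particles. Each has the law defined above. Given the shared particles, the two are independent and identically distributed.

Write $\partial_A(X,Y)=\one[A\subseteq X\cup Y]-\one[A\subseteq X]-\one[A\subseteq Y]$. This lies in $\{-1,0,1\}$, and it vanishes unless $X$ and $Y$ both meet $A$ and together cover it. Define
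\begin{equation}\label{eq:FQ}
\begin{aligned}
F_U(v,A)&=\Pr[A\subseteq\bX_v],\\
Q_U(A,B)&=\frac12\int_0^1\sum_{u,v}W(u,v)\,\E_t\big[\partial_A(\bX_u,\bX_v)\,\partial_B(\bX'_u,\bX'_v)\big]\,dt.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:identity}
On the members of $\mathcal I$ contained in $U$, we have $\Hank(\nu_U)=F_U^\top(I-W)F_U+Q_U$.
\end{lemma}

\begin{proof}
Both sides are bilinear forms on polynomials without constant term, written in the basis $(y_A)$. We compare them in the basis $(1-z_A)$. Fix $A,B$ and let
\[
h_v=\Pr[\bX_v\text{ meets }A],\quad h'_v=\Pr[\bX_v\text{ meets }B],\quad
c_v(t)=\Pr\nolimits_t[\bX_v\text{ meets }A,\ \bX'_v\text{ meets }B].
\]
For $p=1-z_A$ we have $p(X\cup Y)-p(X)-p(Y)=-p(X)p(Y)$. So we must show that
\begin{equation}\label{eq:goal}
\mu_U(X\text{ meets both }A\text{ and }B)=\ip{h,(I-W)h'}+\frac12\int_0^1\ip{c(t),Wc(t)}\,dt.
\end{equation}

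Products and exponentials of vectors are taken coordinatewise. Put $b=(1-h)(1-h')$ and $\xi=tWc$. Conditioning on the first generation gives $1-h=(1-\one_A)e^{-Wh}$, and similarly for $h'$. It also shows that the probability that $\bX_v$ misses $A$ and $\bX'_v$ misses $B$ is $b_ve^{\xi_v}$. This probability equals $1-h_v-h'_v+c_v$, so
\begin{equation}\label{eq:rec}
c=hh'+b(e^\xi-1).
\end{equation}
Since $be^\xi\le1$ for every $t$, we get $\|c(t)-c(t')\|\le\|\xi(t)-\xi(t')\|$. As $\|W\|<1$, it follows that $c$ is Lipschitz in $t$. Define
\[
\Psi(t)=\ip{\one,\ b(e^\xi-1-\xi)+hh'\xi}-\tfrac12\ip{c,\xi}.
\]
Then $\Psi(0)=0$. By \eqref{eq:rec} and the symmetry of $W$, for almost every $t$,
\[
\dot\Psi=\ip{c,\dot\xi}-\tfrac12\ip{\dot c,\xi}-\tfrac12\ip{c,\dot\xi}=\tfrac12\ip{c,Wc}.
\]

Now take $t=1$ and put $H=h+h'-c$. The set $\bX_u\cup\bX_v$ meets both $A$ and $B$ with probability $c_u+c_v-h_uh_v-h'_uh'_v+H_uH_v$. By \eqref{eq:euler}, the left side of \eqref{eq:goal} is
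\[
\ip{\one,\ c-(1-h-h')\xi}-\ip{h,Wh'}-\tfrac12\ip{c,\xi}.
\]
Substituting \eqref{eq:rec} and $1-h-h'=b-hh'$ turns this into $\ip{h,(I-W)h'}+\Psi(1)$.
\end{proof}

\section{Truncating the clusters}\label{sec:trunc}

Fix an integer $R\ge1$. Call a nonempty set \emph{tight} if it lies in a subtree of the support graph with at most $R$ edges. Nonempty subsets of tight sets are tight. Such a subtree is traced by a closed walk of length at most $2R$, so each vertex lies in at most
\[
2\Delta^{2R}\cdot2^R\le K:=\Delta^{4R}
\]
tight sets. Let $\mathcal T$ be the family of tight members of $\mathcal I$.

Run the processes of Section~\ref{sec:clusters} on all of $V$, keeping only generations $0,\dots,R$. Choose a vertex $v(C)$ in each nonempty set $C$. Using the truncated process, define
\[
\nu(C)=\one[C\text{ is tight}]\cdot\E\big[\one[C\subseteq\bX_{v(C)}]/\bn_{v(C)}\big].
\]
Define $F$ and $Q$ by \eqref{eq:FQ} with the truncated processes, with sites in $V$ and sets in $\mathcal T$. Conditioning on the shared particles shows that $Q\succeq0$. The matrix $\Hank(\nu)$ vanishes outside $\mathcal T\times\mathcal T$. On $\mathcal T\times\mathcal T$ define the symmetric error matrix
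\[
E=\Hank(\nu)-F^\top(I-W)F-Q.
\]
If $E(A,B)\ne0$ then $A\cup B$ has diameter at most $2R+1$.

\begin{lemma}[The error is locally small]\label{lem:local}
There is an absolute constant $C_0\ge1$ with the following property. Let $R\ge C_0D\log(2D)$ and $\eta=0.98^{R/4}$. Let $|U|\le\sqrt n$, and let $\mathcal I_U=\{A\in\mathcal I:\Ball(A,2R)\subseteq U\}$. Then
\[
|\nu(A)-\nu_U(A)|\le\eta^2\quad\text{for }A\in\mathcal I_U,
\qquad\text{and}\qquad
\|E_{\mathcal T\cap\mathcal I_U}\|\le\eta^2.
\]
\end{lemma}

We will bound the error entrywise by a sum over large trees. The following lemma handles one tree.

\begin{lemma}\label{lem:tree}
Let $J$ be a symmetric nonnegative matrix on $U$ with $\|J\|\le\beta$. Let $T$ be a tree with $e$ edges, and let $P,P'\subseteq V(T)$ be nonempty sets whose union contains every leaf. For nonnegative functions $f$ on $U^P$ and $g$ on $U^{P'}$,
\[
\sum_{x\in U^{V(T)}}f(x_P)\,g(x_{P'})\prod_{\{a,b\}\in E(T)}J(x_a,x_b)\le\beta^e\|f\|\|g\|.
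\]
\end{lemma}

\begin{proof}
We induct on $e$. The case $e=0$ is Cauchy--Schwarz. Otherwise let $a$ be a leaf with neighbor $b$, and sum over $x_a$ first.

If $a$ lies in only one of the two sets, say $P$, replace $f$ by $\sum_{x_a}J(x_a,x_b)f$. If $a$ lies in both, then since $T$ has another leaf we may assume $P'\ne\{a\}$. By Cauchy--Schwarz we may replace $f$ by $(\sum_{x_a}J(x_a,x_b)^2f^2)^{1/2}$ and $g$ by $(\sum_{x_a}g^2)^{1/2}$.

In both cases $\|g\|$ is unchanged and the new $f$ has norm at most $\beta\|f\|$. If $b$ was already in $P$, the new $f$ is a restriction to a diagonal, which can only reduce its norm. Now apply the inductive hypothesis to $T-a$, with the sets $(P\setminus\{a\})\cup\{b\}$ and $P'\setminus\{a\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Put $J=2W_U$ and $s=D+3$. A \emph{shape} is a tree with two $s$-tuples of marked vertices, in which marks may coincide and every leaf is marked. Shapes are taken up to isomorphism. A shape can be built one mark at a time, by choosing an attachment vertex and a path length. So there are at most $(e+1)^{4s}$ shapes with $e$ edges.

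For a shape $T$, let $M_T(A,B)$ be the sum of $\prod_{\{a,b\}\in E(T)}J(x_a,x_b)$ over all $x\in U^{V(T)}$ that send the first tuple onto $A$ and the second onto $B$. At most $D^s$ tuples have $A$ as their set of entries, so Lemma~\ref{lem:tree} gives $\|M_T\|\le D^s0.98^{e(T)}$. Let $M=\sum_{e(T)>R}(e(T)+1)M_T$. For large $C_0$,
\[
\|M\|\le D^s\sum_{e>R}(e+1)^{4s+1}0.98^e\le\eta^2/4.
\]

Consider one of our processes in $U$ grown from a root, or two independent processes grown from the ends of a root edge $(u,v)$. A \emph{witness} is a pair of $s$-tuples of particles, with site sets $A$ and $B$, whose spanned subtree contains the root or root edge and has more than $R$ edges. The children of every particle, of all kinds together, are Poisson with means at most $J$. Factorial moments of Poisson variables are products of means. So the expected number of witnesses of a given rooted shape is at most the corresponding sum of products of entries of $J$.

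A shape has $e+1$ possible roots and $2e$ possible directed root edges, and $W_U=J/2$. Hence the probability that a witness exists is at most $M(A,B)$, even after summing over all root sites, or over all $(u,v)$ with weights $W(u,v)$.

Let $A,B\in\mathcal I_U$. A truncated process that can reach $A$ or $B$ stays inside $U$. We may therefore identify it with the first $R$ generations of the process in $U$. We now compare the terms of Lemma~\ref{lem:identity} with their truncations. Tuples are padded to length $s$ by repetition.
\begin{itemize}
\item \emph{The term $\nu_U(C)$, where $C=A\cup B$.} By \eqref{eq:palm}, we compare two random variables in $[0,1]$. They differ only if $C$ is covered, and either $C$ is not tight or a particle beyond generation $R$ lies in $C$. Take one particle for each site, using the root for $v(C)$, and take the late particle if there is one. This is a witness.
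\item \emph{The terms $F_U^\top F_U$ and $F_U^\top W_UF_U$.} These involve two independent processes, from a common root (the $0$-coupled process) or from the ends of an edge. The difference comes from the event that they cover $A$ and $B$ respectively, but not both within $R$ generations. Covering particles form a witness.
\item \emph{The term $Q_U$.} The integrands differ by at most $2$. If they differ, then $A$ and $B$ are covered, both sides of the root edge meet $A$, and some particle beyond generation $R$ lies in $A\cup B$. Take covering particles, one particle in $A$ on each side, and the late particle. This is a witness.
\end{itemize}
Each of these four differences is at most $M(A,B)$ in absolute value. The first, with $A=B$, gives the first claim. By Lemma~\ref{lem:identity}, all four together give $|E|\le4M$ entrywise on $\mathcal T\cap\mathcal I_U$.
\end{proof}

\section{Repairing the global spectrum}\label{sec:repair}

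Neither $W$ nor $E$ need have small norm on the whole graph. We now show that a tiny change to $\nu$ makes up for this. Choose an integer $m=m(\Delta)\ge1$ with
\begin{equation}\label{eq:m}
40\,\Delta^{12}\cdot0.98^{(2m-1)/4}\le1,
\end{equation}
and from now on set
\[
L=\lfloor\tfrac1{20}\log_\Delta n\rfloor,\qquad R=\lfloor L/(10m)\rfloor,\qquad \eta=0.98^{R/4}=n^{-\Omega_\Delta(1)}.
\]
Balls of radius $L+2$ have at most $n^{0.1}$ vertices.

\begin{proposition}\label{prop:repair}
Suppose $R\ge\max\{D,\,C_0D\log(2D)\}$. There is a function $\nu'$ on nonempty sets of size at most $2D$, supported on sets of diameter at most $L$, such that $|\nu'|\le\eta$ and $\Hank(\nu+\nu')\succeq-2\eta I$.
\end{proposition}

\begin{proof}
Define a symmetric matrix on $\mathcal T$, extended by zero to $\mathcal I$, by
\[
O=F^\top W^{2mR}F+\eta\,(E/\eta)^{2m}.
\]
Every real $x$ satisfies $1-x+x^{2mR}\ge0$ and $x+x^{2m}\ge-1$. Since $Q\succeq0$, we get
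\begin{equation}\label{eq:almost}
\Hank(\nu)+O\succeq-\eta I.
\end{equation}

\emph{The rows of $O$ are small.} Fix $A\in\mathcal T$ and $o\in A$, and let $U=\Ball(o,L)$. Every set reached from $A$ in at most $2m$ steps of $E$ lies in $\Ball(o,6mR)$, and so belongs to $\mathcal I_U$. Lemma~\ref{lem:local} gives $\|E^{2m}e_A\|\le\eta^{4m}$.

The rows of $F$ sum to at most $\Delta^{R+1}K$ and its columns to at most $\Delta^{R+1}$, so $\|F\|\le K$. The vector $Fe_A$ is supported in $\Ball(o,R)$, so $W^{2mR}$ acts on it as $W_U^{2mR}$. Therefore
\[
\|Oe_A\|\le K^24^{-mR}+\eta^{2m+1}\le\zeta:=2K^2\eta^{2m}.
\]
By \eqref{eq:m} and $D\le R$, we have $2\cdot10^DK\zeta\le\eta$. Also, $O(A,B)\ne0$ only if $A\cup B$ has diameter at most $6mR\le L$.

\emph{Turning $O$ into a moment matrix.} Define
\[
\nu'(C)=\frac12\sum_{A',B'\in\mathcal T:\ A'\cup B'=C}O(A',B').
\]
This has the required support, and $|\nu'|\le9^D\zeta\le\eta$.

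Consider a pair $(A',B')$ that contributes to $\nu'(A\cup B)$. If neither $A'$ nor $B'$ meets both $A$ and $B$, then each lies in $A\setminus B$ or in $B\setminus A$. This forces $A\cap B=\emptyset$ and $\{A',B'\}=\{A,B\}$. Such pairs contribute exactly $O(A,B)\one[A\cap B=\emptyset]$. It follows that $|\Hank(\nu')-O|\le2\Gamma$ entrywise, where
\[
\Gamma(A,B)=\sum_{\substack{A'\cup B'=A\cup B\\ A'\text{ meets both }A\text{ and }B}}|O(A',B')|.
\]

To bound $\|\Gamma\|$, take nonnegative vectors $p,p'$ on $\mathcal I$. Let $p_{A'}$ be the restriction of $p$ to sets that meet $A'$. Fix $A'$. Each $B'$ then occurs with at most $9^D$ pairs $(A,B)$, and each $(A,B)$ occurs with at most $2^D$ sets $B'$. By Cauchy--Schwarz, the contribution of $A'$ to $\ip{p,\Gamma p'}$ is at most $18^{D/2}\zeta\|p_{A'}\|\|p'_{A'}\|$.

Each member of $\mathcal I$ meets at most $DK$ tight sets. Summing over $A'$ and using Cauchy--Schwarz again gives $\|\Gamma\|\le18^{D/2}DK\zeta\le\eta/2$. Together with \eqref{eq:almost}, this proves the proposition.
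\end{proof}

\section{The pseudo-expectation}\label{sec:exp}

A Poisson union of clusters avoids $A$ with probability $e^{-\kappa(A)}$, where $\kappa(A)$ is the intensity of clusters that meet $A$. We use this formula as a definition. Write $N_j$ for the number of subsets of size at most $j$ of the ground set.

\begin{lemma}[Poisson union]\label{lem:exp}
Let $\sigma,\tau\in(0,1]$. On any finite ground set, let $\omega$ satisfy $\Hank(\omega)\succeq-\eps I$, where $0\le\eps\le\frac12(\tau/11)^D$. For $|A|\le2D$ put
\[
\kappa(A)=\tau|A|+\sigma\sum_{\emptyset\ne C\subseteq A}(-1)^{|C|+1}\omega(C).
\]
Then $\pE z_A=e^{-\kappa(A)}$ defines a pseudo-expectation of degree $2D$. Moreover, for $j\le D$ and $p=\sum_{|A|\le j}p_Az_A$,
\begin{equation}\label{eq:nondeg}
\pE p^2\ge\frac{\tau^j}{2N_j^2}\sum_Ae^{-2\kappa(A)}p_A^2.
\end{equation}
\end{lemma}

\begin{proof}
Extend $\omega$ linearly by $\omega(y_C)=\omega(C)$, so that $\kappa(A)=\tau|A|+\sigma\omega(1-z_A)$. For $|A|,|B|\le j$,
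\[
\kappa(A)+\kappa(B)-\kappa(A\cup B)=\tau|A\cap B|+\sigma\,\omega\big((1-z_A)(1-z_B)\big).
\]
In the basis $(y_C)$, the coefficient vectors of $1-z_A$ and $1-z_B$ have inner product $2^{|A\cap B|}-1$. So the matrix
\[
P(A,B)=\sigma\,\omega\big((1-z_A)(1-z_B)\big)+\sigma\eps\,(2^{|A\cap B|}-1)
\]
is positive semidefinite. With $\varphi(i)=\exp(\tau i-\sigma\eps(2^i-1))$, we have
\[
e^{\kappa(A)+\kappa(B)}\,\pE[z_Az_B]=e^{P(A,B)}\,\varphi(|A\cap B|).
\]

For $i\le D$ we have $|\varphi(i)-e^{\tau i}|\le(2e)^D\eps$. So for $r\le j$, the $r$-th forward difference $\varphi_r$ of $\varphi$ at $0$ satisfies $\varphi_r\ge(e^\tau-1)^r-11^D\eps\ge\tau^j/2$. Now $\varphi(i)=\sum_r\varphi_r\binom ir$, and each matrix $\binom{|A\cap B|}{r}$ is positive semidefinite. Hence
\[
\big(\varphi(|A\cap B|)\big)_{A,B}\succeq\tfrac12\tau^j\,\big(2^{|A\cap B|}\big)_{A,B}=\tfrac12\tau^jSS^\top,\qquad S(A,C)=\one[C\subseteq A].
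\]
The entries of $S^{-1}$ lie in $\{0,\pm1\}$, so $SS^\top\succeq N_j^{-2}I$. Finally, $(e^{P(A,B)})_{A,B}$ is the all-ones matrix plus a positive semidefinite matrix. Multiplying entrywise by it preserves the lower bound, which gives \eqref{eq:nondeg}.
\end{proof}

From now on $\tau=\sigma^2$. For $|U|\le\sqrt n$, let $\E_U$ be the functional of Lemma~\ref{lem:exp} for $\omega=\nu_U$. It is a true expectation. The random set is the union of a Poisson process of clusters with intensity $\sigma\mu_U$ and a Poisson process of single points with intensity $\tau$ per site.

\begin{theorem}\label{thm:pe}
There are $c_1,\alpha>0$, depending only on $\Delta$, such that the following holds for large $n$. If $D\log(2D/\sigma)\le c_1\log n$, then there is a pseudo-expectation of degree $2D$ on $\{0,1\}^V$ with these properties.
\begin{enumerate}
\item[(a)] $\pE[pq]=\pE p\cdot\pE q$ whenever $\deg p+\deg q\le2D$ and the variables of $p$ are at distance more than $L$ from those of $q$.
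\item[(b)] If $|Z|\le n^{1/4}$ and $U=\Ball(Z,L)$, then $|\pE z_A-\E_Uz_A|\le n^{-\alpha}$ for all $A\subseteq Z$ with $|A|\le D$.
\item[(c)] $\pE p^2\ge n^{-6j}\sum_Ap_A^2$ for $1\le j\le D$ and $p=\sum_{|A|\le j}p_Az_A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\alpha$ with $\sqrt\eta\le n^{-\alpha}$. For small $c_1$, Proposition~\ref{prop:repair} applies, and we have $2\eta\le\frac12(\tau/11)^D$, $2^{D+1}\eta\le n^{-\alpha}$ and $\tau\ge1/n$. Apply Lemma~\ref{lem:exp} to $\omega=\nu+\nu'$.

The function $\omega$ is supported on sets of diameter at most $L$. So $\kappa$ is additive over sets at distance more than $L$, which gives (a).

In (b), $|U|\le\sqrt n$. Lemma~\ref{lem:local} and Proposition~\ref{prop:repair} give $|\omega(C)-\nu_U(C)|\le2\eta$ for nonempty $C\subseteq A$. So $\kappa(A)$ is within $n^{-\alpha}$ of $\tau|A|+\sigma\mu_U(X\text{ meets }A)$, which lies in $[0,2|A|]$. Also $\kappa(A)\ge0$, because $\pE z_A\le1$. This gives (b).

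Taking $Z=A$ shows that $\kappa(A)\le3|A|$. Now (c) follows from \eqref{eq:nondeg} and $N_j\le n^{2j}$.
\end{proof}

\section{Lower bounds for expansion}\label{sec:lower}

A \emph{$C$-local sum} is a polynomial $\sum_vf_v$ in which $f_v$ depends only on the variables in $\Ball(v,1)$, and the absolute values of the coefficients of each $f_v$ sum to at most $C$. Local sums are concentrated under $\pE$, so a positive mean is enough for a constraint to hold. The following lemma is proved in Appendix~\ref{app:conc}.

\begin{lemma}\label{lem:constraints}
Let $\pE$ be as in Theorem~\ref{thm:pe}, with $D=768(\Delta+1)j\le\log n$, and let $n$ be large in terms of $\Delta$ and $C$. Let $g_1,g_2,g_3$ be $C$-local sums with $\pE g_i\ge n^{0.9}$. Then $\pE[p^2\prod_{i\in I}g_i]\ge0$ for all $I\subseteq\{1,2,3\}$ and all $p$ of degree at most $j$.
\end{lemma}

\begin{proposition}[Hardness criterion]\label{prop:criterion}
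Let $W$ be $\Delta$-subcritical, let $f$ be a $C$-local sum, and let $1/C\le a\le C$. For each $v$, let $\mathcal B_v$ be a list of at most $C$ subsets of $\Ball(v,1)\setminus\{v\}$. Suppose that
\begin{enumerate}
\item $f-\sum_v\sum_{B\in\mathcal B_v}y_v(1-z_B)$ is a sum of nonnegative functions of at most $\Delta+1$ variables;
\item $\gamma\sum_{B\in\mathcal B_v}(1-e^{-W(v,B)})\ge1.02\,a$ for every $v$.
\end{enumerate}
Then for every $\delta$, the system $1\le|y|\le\delta n$, $f\ge a|y|$ is $c$-hard, where $c=c(\Delta,C)>0$.
\end{proposition}

\begin{proof}
Suppose there is a $(j,k)$-refutation with $j\log(2jk/\delta)<c\log n$. Taking $c$ small forces $n$ to be large. Put $D=768(\Delta+1)j$ and $\sigma=c_0\delta$, where $c_0=c_0(\Delta,C)$ is small. For small enough $c$, Theorem~\ref{thm:pe} applies, $D\le\log n$, and $n^{-\alpha}\le\sigma^2$. We show that $\pE$ is nonnegative on each term of the refutation, which is a contradiction.

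\emph{The constraints.} Apply Theorem~\ref{thm:pe}(b) with $Z=\Ball(v,1)$. For $A\subseteq Z$ it gives
\[
\pE[1-z_A]=\sigma\mu_U(X\text{ meets }A)+O_\Delta(\sigma^2).
\]
Since $y_v(1-z_B)=(1-z_{\{v\}})+(1-z_B)-(1-z_{B\cup\{v\}})$, Lemma~\ref{lem:stats} yields
\[
\tfrac12\sigma-O_\Delta(\sigma^2)\le\pE y_v\le\sigma+O_\Delta(\sigma^2),\qquad
\pE[y_v(1-z_B)]\ge\sigma\gamma\big(1-e^{-W(v,B)}\big)-O_\Delta(\sigma^2).
\]
By the two hypotheses, each of the local sums $|y|-1$, $\delta n-|y|$ and $f-a|y|$ has pseudo-expectation at least $\sigma n/(100C)\ge n^{0.9}$. Lemma~\ref{lem:constraints} now handles the terms $s_I\prod_{i\in I}g_i$.

\emph{The free inequalities.} Let $q=\sum_{|A|\le2j}q_Az_A$ be nonnegative, with its variables in a set $Z$ of size at most $k\le n^{1/4}$. Normalize so that $\sum q_A^2=1$. Put $N=(k+1)^{2j}$ and $U=\Ball(Z,L)$. Then $0\le q\le\sqrt N$. Apply \eqref{eq:nondeg} to $\E_U$ on the ground set $Z$, where $\kappa(A)\le2|A|$. This gives
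\[
\E_Uq\ge N^{-1/2}\,\E_Uq^2\ge\tfrac12\tau^{2j}e^{-8j}N^{-5/2}.
\]
By Theorem~\ref{thm:pe}(b), $|\pE q-\E_Uq|\le\sqrt N\,n^{-\alpha}$. For small $c$ the error is less than the lower bound, so $\pE q\ge0$.
\end{proof}

In the remaining proofs we may assume that $n$ is large and $\delta n\ge\sqrt n$. Otherwise $c$-hardness is automatic for small $c$.

\subsection{Edge expansion}

Let $G$ be $d$-regular with adjacency matrix $A_G$. Take $W=\theta A_G$, let $f=2\sum_{\{u,v\}\in E(G)}y_uy_v$, and let $\mathcal B_v$ list the neighbors of $v$ as singletons. By Proposition~\ref{prop:criterion}, $\Dense(G,\delta,a)$ is hard provided that $W$ is subcritical and
\begin{equation}\label{eq:edgecond}
d\,(1-e^{-\theta})\,(1-2\theta^2d-\theta/2)\ge1.02\,a.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $a=d^{1/3}/4$. We may assume that the system has no solution. Considering a single edge shows that $a>1$.

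Let $|U|\le\sqrt n$. Every nonempty subset of $U$ has a vertex with fewer than $a$ neighbors in that subset. Removing such vertices one at a time gives $(A_G)_U=P+P^\top$, where $P\ge0$ has row sums at most $a$ and column sums at most $d$. Thus $\|(A_G)_U\|\le2\sqrt{ad}$, and $W$ is subcritical for $\theta=1/(5\sqrt{ad})$.

We have $\theta\le0.2$ and $\theta^2d\le0.04$. So the left side of \eqref{eq:edgecond} is at least $0.9\cdot0.82\cdot\theta d$. Since $\theta d=\frac15\sqrt{d/a}=1.6a$, the condition holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}, part 1]
The norm of a symmetric nonnegative matrix is its largest eigenvalue. So for $|U|\le\sqrt n$ we have $\|(A_G)_U\|\le2\sqrt d+d|U|/n\le2.01\sqrt d$. Take $\theta=0.49/(2.01\sqrt d)$. For $d\ge100$, the left side of \eqref{eq:edgecond} is at least $0.243\cdot0.987\cdot0.868\sqrt d>0.204\sqrt d$.
\end{proof}

\subsection{Vertex expansion}

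Let $G$ be $(d_1,d_2)$-biregular with $2\le d_1\le d_2$. For $U\subseteq V$, let $\Lambda_U$ be the $U\times V'$ biadjacency matrix.

\begin{lemma}\label{lem:vertex}
Suppose $\|\Lambda_U\|^2\le\rho$ for all $|U|\le\sqrt n$, where $d_2\le\rho\le2d_1d_2$. Then $\Lossy(G,\delta,\ell)$ is $c$-hard for $\ell=d_1d_2/(50\rho)$, with $c=c(d_1,d_2)$.
\end{lemma}

\begin{proof}
For $u\ne v$ put $W(u,v)=\frac{2}{5\rho}|N(u)\cap N(v)|$. Then $W_U\le\frac2{5\rho}\Lambda_U\Lambda_U^\top$ entrywise, so $W$ is $d_1d_2$-subcritical.

For a left set $S$, let $i_r=|N(r)\cap S|$. The last constraint of the system reads $f\ge2\ell|y|$, where
\[
f=2\big(d_1|S|-|N(S)|\big)=\sum_{r\in V'}2\max\{i_r-1,0\}.
\]
This is a local sum. Its $r$-th term is at least $i_r\one[i_r\ge2]=\sum_{v\in N(r)}y_v(1-z_{N(r)\setminus\{v\}})$. So the first hypothesis of Proposition~\ref{prop:criterion} holds when $\mathcal B_v$ lists the sets $N(r)\setminus\{v\}$ for $r\in N(v)$.

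Each such set $B$ has $W(v,B)\ge d_2/(5\rho)$, and $d_2/(5\rho)\le0.2$. The second hypothesis follows, because
\[
\frac14\cdot d_1\cdot\frac{0.9\,d_2}{5\rho}\ge1.02\cdot2\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Let $\ell=\sqrt{d_1}/20$. We may assume that the system has no solution. Considering two vertices with a common neighbor shows that $\ell>1/2$.

Let $|U|\le\sqrt n$. For every nonempty $S\subseteq U$, at most $2(d_1|S|-|N(S)|)<2\ell|S|$ edges lead from $S$ to non-unique neighbors. So some vertex of $S$ has fewer than $2\ell$ such edges. Remove such vertices from $U$ one at a time. Write $\Lambda_U=P_1+P_2$, where $P_1$ holds the edges that led to a unique neighbor when their left end was removed.

Then $P_1$ has row sums at most $d_1$ and column sums at most $1$. The matrix $P_2$ has row sums at most $2\ell$ and column sums at most $d_2$. Hence
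\[
\|\Lambda_U\|^2\le2d_1+4\ell d_2\le8\ell d_2.
\]
Apply Lemma~\ref{lem:vertex} with $\rho=8\ell d_2$, for which $d_1d_2/(50\rho)=d_1/(400\ell)=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}, part 2]
For $|U|\le\sqrt n$ we have $\|\Lambda_U\|^2\le\lambda_2^2+d_1d_2|U|/n\le\lambda_2^2+d_2$. Apply Lemma~\ref{lem:vertex} with $\rho=\lambda_2^2+d_2$.
\end{proof}

\appendix
\section{Concentration of local sums}\label{app:conc}

\begin{proof}[Proof of Lemma~\ref{lem:constraints}]
Put $Y_i=g_i/\pE g_i-1$. This is a sum over $v$ of terms with pseudo-expectation zero. The $v$-th term depends only on $\Ball(v,1)$, and its coefficients have total absolute value at most $2Cn^{-0.9}$. Here and below we use that $0\le\pE y_A\le1$ for $|A|\le D$.

Consider a product of $t\le D/(\Delta+1)$ factors, each one of the $Y_i$. Expand it over tuples $(v_1,\dots,v_t)$. Join two indices when their vertices are within distance $L+2$. By Theorem~\ref{thm:pe}(a), a tuple contributes zero if some index is isolated. Otherwise there are at most $t/2$ components. By choosing a spanning forest, we see that there are at most $(t+1)^tn^{t/2}n^{0.1t}$ such tuples. So for large $n$, the pseudo-expectation of the product has absolute value at most
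\[
\big(2C(t+1)n^{-0.3}\big)^t\le n^{-t/4}.
\]

Let $Y=\prod_{i\in I}(1+Y_i)-1$. It is a sum of at most seven products, each with between one and three factors. Choose a power of two $h$ with $64j\le h<128j$. Then $6h(\Delta+1)\le D$, and so $\pE Y^{2h}\le7^{2h}n^{-h/2}$.

By Theorem~\ref{thm:pe}(c), we may normalize a nonzero $p$ so that $\pE p^2=1$. Then $(\sum_A|p_A|)^2\le N_jn^{6j}\le n^{8j}$, and hence $\pE p^4\le n^{16j}$. Repeated use of Cauchy--Schwarz gives
\[
\big|\pE[Yp^2]\big|^h\le\pE[Y^hp^2]\le\big(\pE Y^{2h}\cdot\pE p^4\big)^{1/2}\le7^hn^{8j-h/4}\le(7n^{-1/8})^h<1.
\]
Therefore $\pE[(1+Y)p^2]>0$. Since $\prod_{i\in I}g_i$ is a positive multiple of $1+Y$, the lemma follows.
\end{proof}

\end{document}
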